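\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem*{assumptionA}{Assumption A}
\newtheorem*{assumptionB}{Assumption B}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Mat}{\mathbf{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
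\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ovt}{\mathbin{\bar{\otimes}}}

\begin{document}

\title[Strongly solid W$^*$-superrigid groups]{Strongly solid group factors which remember their group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finitely generated torsion-free groups $\Gamma$ whose ${\rm II_1}$ factor $L(\Gamma)$ is strongly solid, has the Haagerup property and the complete metric approximation property, and is not isomorphic to an amplification of the von Neumann algebra of any other group. More precisely, if $H$ is any countable group and $L(H) \cong L(\Gamma)^t$, then $t = 1$ and the isomorphism comes from a group isomorphism, up to a character and an inner automorphism. There are continuum many such groups. Each is an amalgamated free product of two solvable groups, and belongs to the class that Houdayer used to separate strongly solid factors from interpolated free group factors.
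\end{abstract}

\subjclass[2020]{Primary 46L10; 46L36. Secondary 20E06; 46L54}

\keywords{Strong solidity; W$^*$-superrigidity; Intertwining techniques; Free Hilbert transform}

\maketitle

\section{Introduction}

A ${\rm II_1}$ factor is {\it strongly solid} if the normalizer of each of its diffuse amenable subalgebras generates an amenable algebra. Ozawa and Popa \cite{OP} established this property for the free group factors. They asked whether a non-amenable strongly solid factor with the complete metric approximation property (c.m.a.p.) has to be an interpolated free group factor. Houdayer \cite{Ho} gave a negative answer by means of the following groups.

\begin{assumptionA}[\cite{Ho}]
Let $m \geq 2$. An infinite countable amenable group $\Lambda$ acts by automorphisms on infinite countable abelian groups $\Upsilon_1, \dots, \Upsilon_m$, and acts freely on each $\Upsilon_i \backslash \{e\}$. Put $\Upsilon = \Upsilon_1 \ast \cdots \ast \Upsilon_m$, $\Gamma_i = \Upsilon_i \rtimes \Lambda$ and
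\begin{equation*}
\Gamma = \Upsilon \rtimes \Lambda = \Gamma_1 \ast_\Lambda \cdots \ast_\Lambda \Gamma_m.
\end{equation*}
\end{assumptionA}

By \cite[Theorem A]{Ho}, $L(\Gamma)$ is then a non-amenable strongly solid factor with the Haagerup property and the c.m.a.p., and it is not an amplification of any $L(\F_n)$. Many more strongly solid factors are known today. They include free Bogoljubov crossed products \cite{HS}, the factors of ICC hyperbolic groups \cite{CS}, and amalgamated free products over mixing amenable subalgebras \cite{Io2, Va}. The solution of the Peterson--Thom conjecture \cite{Ha, BeC, BoC} implies that Houdayer's factors do not even embed into a free group factor (see \cite{HJK}). None of these results recovers a group from its von Neumann algebra. For the free groups themselves this is impossible, and according to the recent preprint \cite{OAI} even the rank is lost.

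A group that can be recovered from its von Neumann algebra, among all countable groups, is called {\it W$^*$-superrigid}. The first examples are due to Ioana, Popa and Vaes \cite{IPV}, and further families appear in \cite{BV, CI, CIOS}. All these groups contain an infinite amenable subgroup with non-amenable normalizer, which is what strong solidity forbids. We show that W$^*$-superrigidity nevertheless occurs within Houdayer's class. Thus, in his theorem, the free groups can be replaced by {\it all} groups other than $\Gamma$, provided $\Gamma$ is chosen as follows.

\begin{assumptionB}
The group $\Gamma$ satisfies Assumption A, and $\Lambda$ is torsion-free and ICC. There are subgroups $A_1, \dots, A_l$ of $\Lambda$ and non-trivial subgroups $K_1, \dots, K_l$ of $\Upsilon$, each $K_j$ lying in one of the $\Upsilon_i$, such that:
\begin{enumerate}
\item $A_j$ normalizes $K_j$ and has finitely many orbits on $K_j$;
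\item $A_j$ contains a non-trivial abelian normal subgroup of $\Lambda$;
\item $\Lambda = A_1 A_2 \cdots A_l$ as a set, and $\Gamma$ is generated by $\Lambda, K_1, \dots, K_l$.
\end{enumerate}
\end{assumptionB}

The model for (1) is the multiplicative group $\Q_{>0}$ acting on $\Q$. For instance, take $\Lambda = (\Z \wr \Z) \times (\Z \wr \Z)$. This group is the product of two subgroups $A_1, A_2$ isomorphic to $\Q_{>0}$. Assumption B holds for
\begin{equation*}
\Gamma = \Big( \bigoplus_{\Lambda/A_1} \Q \; \ast \; \bigoplus_{\Lambda/A_2} \Q \Big) \rtimes \Lambda
\end{equation*}
(see Section \ref{examples}). We write $(u_g)_{g \in \Gamma}$ and $(v_s)_{s \in H}$ for the canonical unitaries of $L(\Gamma)$ and $L(H)$. Our main result reads as follows.

\begin{theoremA}
Let $\Gamma$ satisfy Assumption B, so that $L(\Gamma)$ is strongly solid and has the Haagerup property and the c.m.a.p. Let $H$ be any countable group, let $t > 0$, and let $\beta : L(H) \to L(\Gamma)^t$ be a $\ast$-isomorphism. Then $t = 1$, and there are an isomorphism $\delta : H \to \Gamma$, a character $\chi : H \to \T$ and a unitary $w \in L(\Gamma)$ such that
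\begin{equation*}
\beta(v_s) = \chi(s) \, w u_{\delta(s)} w^*, \quad \forall s \in H.
\end{equation*}
\end{theoremA}

We do not know of an earlier W$^*$-superrigid group with strongly solid factor in the literature. Theorem A fails under Assumption A alone, and its conclusion forces $\Lambda$ to be ICC (see Subsection \ref{sharp}). On the other hand, Assumption B leaves a lot of room.

\begin{theoremB}
There are continuum many pairwise non-isomorphic torsion-free groups $\Gamma$ on six generators which satisfy Assumption B. The strongly solid factors $L(\Gamma)$ are pairwise not stably isomorphic, have trivial fundamental group, and satisfy $\Out(L(\Gamma)) \cong \Hom(\Gamma, \T) \rtimes \Out(\Gamma)$.
\end{theoremB}

The usual sources of rigidity are absent from $L(\Gamma)$: there is no property (T), and diffuse subalgebras have amenable relative commutants. We use instead a feature pointed out in \cite{Ho}, namely that $L(\Lambda)$ has several amenable extensions which together generate a non-amenable algebra. For every group satisfying Assumption A, this pins down the position of $L(\Lambda)$.

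\begin{theoremC}
Let $\Gamma = \Upsilon \rtimes \Lambda$ and $\Gamma' = \Upsilon' \rtimes \Lambda'$ satisfy Assumption A. Every embedding of $L(\Gamma')$ into a finite corner of $\mathbf{B}(\ell^2) \ovt L(\Gamma)$ is unitarily conjugate to one which maps $L(\Lambda')$ into $\mathbf{B}(\ell^2) \ovt L(\Lambda)$.
\end{theoremC}

We prove Theorem C with coefficients in an arbitrary tracial algebra (Theorem \ref{key}). The compactified Bass--Serre tree of $\Gamma$ acts on the $L^2$-space of the ultrapower, in the spirit of Ozawa's note \cite{Oz}. This rests on the $L^4$-boundedness of the free Hilbert transform, due to Mei and Ricard \cite{MR}. From a variant of their Cotlar identity we derive a form of Popa's asymptotic orthogonality \cite{Po83}. It shows that if unitaries of $\Lambda'$ escape from $L(\Lambda)$, they must do so in a ``direction'' fixed by $\Upsilon'_1$, and also in one fixed by $\Upsilon'_2$. Here a direction is the support of a central state; such states were used for maximal amenability in \cite{BC}. Amenability of the boundary action makes the two directions orthogonal.

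To prove Theorem A, we follow \cite{PV10, IPV} and apply this result to the comultiplication $v_s \mapsto v_s \otimes v_s$. Condition (1) in Assumption B yields relations with three variable letters from $\Lambda$. Since $\Lambda$ is malnormal, these relations force the unitaries $u_a$, $a \in \Lambda$, to have a large Fourier coefficient with respect to $H$. We then recognize $L(\Lambda)$ as the algebra of a subgroup of $H$, using a variant of Ioana's ultrapower argument \cite{Io1}. We conclude with the height criterion of \cite{IPV, KV, PV22}.

Section \ref{preliminaries} collects what we need on intertwining and on heights. Section \ref{intermediate} contains the key result and the proof of Theorem C. Theorems A and B are proven in Sections \ref{superrigid} and \ref{examples}.

\section{Preliminaries}\label{preliminaries}

\subsection{Intertwining techniques}

For a von Neumann algebra $M$, we write $(M)_1$ for its unit ball, $M^n = \Mat_n(\C) \otimes M$ and $M^\infty = \mathbf{B}(\ell^2) \ovt M$. A {\it row} over a tracial algebra $(M, \tau)$ is a partial isometry $w = [w_1 \; w_2 \; \cdots]$ with entries in $M$. It satisfies $ww^* \in M$ and $\sum_l \|w_l\|_2^2 < \infty$.

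\begin{theo}[Popa, {\cite[Section 2]{Po06}}]\label{popa}
Let $(M, \tau)$ have separable predual. Let $Q \subset pMp$ and $B \subset M$ be von Neumann subalgebras, and let $\cG \subset \cU(Q)$ be a group which generates $Q$. The following conditions are equivalent, and we write $Q \preceq B$ when they hold.
\begin{enumerate}
\item There are a normal $\ast$-homomorphism $\psi : Q \to B^n$ and a non-zero finite row $w = pw$ with $yw = w\psi(y)$ for all $y \in Q$.
\item $pL^2(M)$ contains a non-zero $Q$-$B$ sub-bimodule that is finitely generated over $B$.
\item No sequence $(y_k)$ in $\cG$ satisfies $\|E_B(x y_k x')\|_2 \to 0$ for all $x, x' \in M$.
\end{enumerate}
\end{theo}

For subgroups $G_1, G_2$ of a group $G$, one has $L(G_1) \preceq L(G_2)$ if and only if $G_1 \cap gG_2g^{-1}$ has finite index in $G_1$ for some $g \in G$ (see e.g.\ \cite[Section 2]{CI}).

In the rest of this subsection, $G$ is a countable group, $(N, \tau)$ is a tracial algebra with separable predual, and $\cM = N \ovt L(G)$. For $Z \subset G$, let $P_Z$ be the orthogonal projection of $L^2(\cM)$ onto $L^2(N) \otimes \ell^2(Z)$. Fix a subgroup $\Sigma < G$ and put $\cM_\Sigma = N \ovt L(\Sigma)$, so that $P_\Sigma$ is the conditional expectation onto $\cM_\Sigma$. If $Z$ is a finite union of sets $g \Sigma g'$, then $P_Z$ is a bounded normal map on $\cM$, by inclusion-exclusion.

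\begin{df}
A bounded subset of $\cM$ is {\it $\Sigma$-small} if for every $\varepsilon > 0$ there is a finite set $F \subset G$ such that $\|x - P_{F \Sigma F}(x)\|_2 \leq \varepsilon$ for all its elements $x$.

A bounded sequence $(y_k)$ in $\cM$ is {\it null} if $\|P_{\{g\}}(y_k)\|_2 \to 0$ for all $g \in G$. It is {\it $\Sigma$-mixing} if $\|P_{g_1(\Sigma \cap g \Sigma g^{-1})g_2}(y_k)\|_2 \to 0$ for all $g_1, g_2 \in G$ and $g \in G \backslash \Sigma$.
\end{df}

These three properties are preserved by sums, by $P_\Sigma$ and by uniform $\|\cdot\|_2$-approximation. By Kaplansky's density theorem, they are also preserved by left and right multiplication with a fixed element of $\cM$. If $\Sigma$ is {\it almost malnormal}, i.e.\ $\Sigma \cap g \Sigma g^{-1}$ is finite for $g \notin \Sigma$, then null sequences are $\Sigma$-mixing.

The next three lemmas are standard, and the first two go back to \cite[Theorem 3.1]{Po06}. We prove them in the form that we need.

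\begin{lem}\label{mixing}
Let $Y_k, Y'_k$ be contractions in $\cM_\Sigma^\infty$ such that each matrix entry of $(Y_k)$ is a $\Sigma$-mixing sequence. If $\xi \in L^2(\cM^\infty)$ satisfies $Y_k \xi Y'_k = \xi$ for all $k$, then $\xi \in L^2(\cM_\Sigma^\infty)$.
\end{lem}

\begin{proof}
The vector $\xi - P_\Sigma(\xi)$ satisfies the same equations. So it suffices to show that $\langle Y_k \eta Y'_k, \eta' \rangle \to 0$ for $\eta, \eta' \perp L^2(\cM_\Sigma^\infty)$. We may assume that $\eta, \eta'$ each have one non-zero entry, equal to $x \otimes u_g$ and $x' \otimes u_{g'}$ respectively, with $x, x' \in (N)_1$ and $g, g' \notin \Sigma$. For a suitable entry $y_k$ of $Y_k$, the inner product is then bounded by
\begin{equation*}
\|P_\Sigma(u_{g'}^* y_k u_g)\|_2 = \|P_{\Sigma \cap g' \Sigma g^{-1}}(y_k)\|_2.
\end{equation*}
This tends to $0$, since $\Sigma \cap g' \Sigma g^{-1}$ is empty or a coset of $\Sigma \cap g' \Sigma g'^{-1}$.
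\end{proof}

\begin{lem}\label{location}
Let $Q \subset p\cM p$ be a von Neumann subalgebra containing a $\Sigma$-mixing sequence of unitaries $(y_k)$, and put $R = \mathcal{N}_{p \cM p}(Q)''$. There is a row $w$, possibly zero, such that $q = ww^*$ belongs to $R' \cap p\cM p$ and
\begin{equation*}
w^* R w \subset \cM_\Sigma^\infty, \qquad Q(p - q) \npreceq \cM_\Sigma.
\end{equation*}
The set $(R)_1 q$ is $\Sigma$-small. If $Q$ is generated by a $\Sigma$-small group of unitaries, then $q = p$.
\end{lem}

\begin{proof}
Let $q_0 \in Q' \cap p \cM p$ be a projection with $Qq_0 \preceq \cM_\Sigma$. Take a non-zero finite row $v = q_0 v$ and $\psi : Q \to \cM_\Sigma^n$ with $yv = v\psi(y)$. Cutting down $\psi$, we may assume that $\psi(p)$ is the support of $P_\Sigma(v^*v)$. The entries of $\psi(y_k) P_\Sigma(v^*v) = P_\Sigma(v^* y_k v)$ are $\Sigma$-mixing, hence so are those of $\psi(y_k)$. As $v^*v$ commutes with $\psi(Q)$, Lemma \ref{mixing} gives $v^*v \in \cM_\Sigma^n$. Thus $v^* Q v \subset \cM_\Sigma^n$ and $vv^* \in Q'$.

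Take a maximal family of such rows $v$ with mutually orthogonal $vv^*$, and let $w$ be their concatenation. Then $q = ww^*$ commutes with $Q$, $w^*Qw \subset \cM_\Sigma^\infty$ and $Q(p-q) \npreceq \cM_\Sigma$. Let $u \in \mathcal{N}_{p\cM p}(Q)$. We have
\begin{equation*}
(w^* y_k w)(w^* u w)(w^* u^* y_k^* u w) = w^* u w,
\end{equation*}
so $w^*uw \in \cM_\Sigma^\infty$ by Lemma \ref{mixing}. For each $v$ in the family, the entries of $(p-q)uv$ generate a right $\cM_\Sigma$-module that is invariant under $Q$. They must therefore vanish. Hence $uq = quq$ for all $u$, and $q$ commutes with $R$.

The series $xq = \sum_{l, l'} w_l (w_l^* x w_{l'}) w_{l'}^*$ converges in $\|\cdot\|_2$, uniformly for $x \in (R)_1$. So $(R)_1 q$ is $\Sigma$-small. Finally, if $\cG$ is a $\Sigma$-small group generating $Q$, then $\cG(p-q)$ is $\Sigma$-small. By Theorem \ref{popa}(3), this forces $q = p$.
\end{proof}

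We say that an $\cM$-$\cM$ bimodule is {\it induced from $\Sigma$} if it carries projections $(e_x)_{x \in G/\Sigma}$ with sum $1$, which commute with the left action of $N$ and the right action of $\cM$, and which satisfy $u_g e_x u_g^* = e_{gx}$.

\begin{lem}\label{induced}
Let $\cG \subset \cU(p \cM p)$ be a group, and let $\xi = p\xi$ be a non-zero vector in a bimodule induced from $\Sigma$. Assume that for each $y \in \cG$ there is $y' \in (\cM)_1$ with $y \xi y' = \xi$. Then $\cG'' \preceq \cM_\Sigma$.
\end{lem}

\begin{proof}
Otherwise, choose $y_k \in \cG$ with $\|P_{g \Sigma g'}(y_k)\|_2 \to 0$ for all $g, g'$. Given $x, x' \in G/\Sigma$, put $Z = \{g : gx = x'\}$. Then $e_{x'} y_k e_x = P_Z(y_k) e_x \to 0$ strongly. Hence $\langle y_k \eta y_k', \eta' \rangle \to 0$ for all vectors $\eta, \eta'$. Taking $\eta = \eta' = \xi$ gives a contradiction.
\end{proof}

\subsection{Heights}

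Let $H$ be a countable group. The {\it height} of $x = \sum_s c_s \otimes v_s \in L(H)^n$ is $\max_s \|c_s\|_2$. A set has {\it positive height} if the heights of its elements are bounded away from $0$. We write $\T H = \{\lambda v_s : \lambda \in \T, s \in H\}$, and $C_H(s)$ for the centralizer of $s$. The next theorem is \cite[Lemma 2.4]{PV22}. It extends \cite[Theorem 3.1]{IPV} and \cite[Theorem 4.1]{KV} to amplifications.

\begin{theo}[Ioana--Popa--Vaes, Krogager--Vaes, Popa--Vaes]\label{height}
Let $H$ be an ICC group, let $p \in L(H)^n$ be a non-zero projection, and let $\cG \subset \cU(pL(H)^np)$ be a subgroup such that:
\begin{enumerate}
\item $(\Ad y)_{y \in \cG}$ has no non-zero finite dimensional invariant subspace in $L^2(pL(H)^np) \ominus \C p$;
\item $\cG'' \npreceq L(C_H(s))^n$ for all $s \in H \backslash \{e\}$;
\item $\cG$ has positive height.
\end{enumerate}
Then $(\Tr \otimes \tau)(p) = 1$ and, once $pL(H)^np$ is identified with $L(H)$, the group $\cG$ is unitarily conjugate to a subgroup of $\T H$.
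\end{theo}

A subgroup $G < \Gamma$ is {\it relatively ICC} if $\{g k g^{-1} : g \in G\}$ is infinite for all $k \in \Gamma \backslash \{e\}$. Equivalently, $(\Ad u_g)_{g \in G}$ has no non-zero finite dimensional invariant subspace in $\ell^2(\Gamma) \ominus \C 1$. When $L(\Gamma) = L(H)$, we say that a unitary $w$ is {\it adapted} to $G$ if $w u_g w^* \in \T H$ for all $g \in G$.

\begin{lem}\label{glue}
Assume that $L(\Gamma) = L(H)$ and that $G < \Gamma$ is relatively ICC. If $w_1, w_2$ are adapted to $G$, then $w_2 w_1^* \in \T H$.
\end{lem}

\begin{proof}
Write $w_j u_g w_j^* \in \T v_{\delta_j(g)}$ and $x = w_2 w_1^*$. The function $s \mapsto |\tau(x v_s^*)|$ is invariant under $s \mapsto \delta_2(g) s \delta_1(g)^{-1}$. Let $F$ be the finite set on which it is maximal. The span of $\{x^* v_s : s \in F\}$ is invariant under all $\Ad(w_1 u_g w_1^*)$, so it equals $\C 1$.
\end{proof}

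\section{An intermediate step}\label{intermediate}

\subsection{The boundary of the tree and the ultrapower}\label{boundary}

Let $\Gamma$ satisfy Assumption A, and put $\Gamma_0 = \Lambda$. Let $(N, \tau)$ have separable predual. Put $\cM = N \ovt L(\Gamma)$ and $\cM_j = N \ovt L(\Gamma_j)$, so that $\cM = \cM_1 \ast_{\cM_0} \cdots \ast_{\cM_0} \cM_m$.

The Bass--Serre tree $\cT$ has vertex set $V = \bigsqcup_{j=0}^m \Gamma/\Gamma_j$. Writing $o_j$ for the vertex $\Gamma_j$, its edges are the pairs $\{g o_0, g o_j\}$ with $j \geq 1$. Since $\Lambda$ acts freely on $\Upsilon \backslash \{e\}$, it is malnormal in $\Gamma$. For $j \geq 1$, the geodesic between two distinct vertices of $\Gamma o_j$ contains two distinct vertices of $\Gamma o_0$. So each $\Gamma_j$ is malnormal as well.

A {\it half-tree} is one of the two components obtained by removing an edge of $\cT$. Let $\cC$ be the $\ast$-algebra generated by the indicator functions of half-trees. It is dense in $C(X)$, where $X = V \cup \partial \cT$ is the usual compactification. Balls of $\cT$ are closed in $X$. The vertex stabilizers are amenable, so the action $\Gamma \curvearrowright X$ is amenable \cite[Proposition 5.2.1 and Lemma 5.2.6]{BO}. Hence the full and reduced crossed products $C(X) \rtimes \Gamma$ coincide and are nuclear \cite[Theorem 4.3.4]{BO}.

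For $f \in C(X)$, define operators on $L^2(\cM)$ by
\begin{equation*}
m_f = \sum_{g \in \Gamma} f(g o_0) P_{\{g\}}, \qquad m'_f = \sum_{g \in \Gamma} f(g^{-1} o_0) P_{\{g\}}.
\end{equation*}
Thus $m'_f(\xi) = m_{\bar f}(\xi^*)^*$. Suppose that $f$ is the indicator of the half-tree which contains $o_j$ but not $o_0$. Then $m_f$ is the projection onto the reduced words that begin in $\cM_j \ominus \cM_0$. Mei and Ricard proved that, in any tracial amalgamated free product, this projection is bounded on $L^r$ for $1 < r < \infty$ \cite[Theorem 3.5]{MR}. Taking translates, complements and products, we see that $m_f$ and $m'_f$ are bounded on $L^4(\cM)$ for all $f \in \cC$.

Fix a free ultrafilter $\omega$ on $\N$, and view $\cH = L^2(\cM^\omega)$ inside the Hilbert space ultrapower of $L^2(\cM)$. Sequences bounded in $L^4(\cM)$ define vectors of $\cH$, so $m_f$ and $m'_f$ preserve $\cH$. The representation $f \mapsto m_f$ of $C(X)$ on $\cH$ is covariant for the left action of $\Gamma$ and commutes with $N$. Let $\cA \subset \mathbf{B}(\cH)$ be the von Neumann algebra generated by the $m_f$ and the left action of $\cM$. Inside $\cH$, put
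\begin{equation*}
\cH_0 = \bigcap_{g \in \Gamma} \ker P_{\{g\}}, \qquad \cK = \bigcap_{g, g' \in \Gamma} \ker P_{g \Lambda g'}, \qquad \cL = \cH_0 \ominus \cK.
\end{equation*}
These are $\cM$-$\cM$ sub-bimodules. The space $\cK$ is invariant under $\cA$ and under $\xi \mapsto \xi^*$. The projection $e_\cK$ onto it is the decreasing limit of the projections $1 - P_{F \Lambda F}$, for $F \subset \Gamma$ finite. We will use the following remark twice. If $\cS \subset \cT$ is a finite subtree, there is a finite set $F \subset \Gamma$ such that
\begin{equation}\label{disjoint}
\cS \text{ and } g\cS \text{ have no common edge, for all } g \notin F \Lambda F.
\end{equation}
Indeed, every edge has an endpoint in $\Gamma/\Lambda$.

\begin{lem}\label{infinity}
On $\cK$, the algebra $\cA$ commutes with the right action of $\cM$. The bimodule $\cL$ is induced from $\Lambda$.
\end{lem}

\begin{proof}
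Let $f \in \cC$ and $g' \in \Gamma$. Let $\cS$ contain $o_0$, $g'o_0$ and the edges used to define $f$. By (\ref{disjoint}), $f(gg'o_0) = f(go_0)$ for $g \notin F \Lambda F$. So on $\cK$, $m_f$ commutes with right multiplication by $u_{g'}$. It clearly commutes with the right action of $N$, and the first assertion follows by normality.

By malnormality, the sets $g \Lambda g'$, indexed by $(g\Lambda, \Lambda g') \in \Gamma/\Lambda \times \Lambda \backslash \Gamma$, pairwise meet in at most one point. On $\cH_0$, the projections $P_{g \Lambda g'}$ are thus mutually orthogonal, and their sum is the projection onto $\cL$. Put $e_{g\Lambda} = \sum_{\Lambda g'} P_{g \Lambda g'}$.
\end{proof}

A group element that is large relative to $\Lambda$ sends the complement of a neighborhood of its repelling point into a neighborhood of its attracting point. Here is the analogue for operators.

\begin{prop}\label{pingpong}
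Let $z \in \cM^\omega \cap \cK$, and let $e \in \cA$ be a projection which fixes the vectors $z$ and $z^*$. Then $\langle z \xi, \eta \rangle = 0$ for all $\xi, \eta \in (1 - e)\cH$.
\end{prop}

\begin{proof}
Let $f, f' \in \cC$. Let $\cS$ be a finite subtree containing $o_0$ and the edges used to define $f$ and $f'$, and take $F$ as in (\ref{disjoint}). We claim that
\begin{equation}\label{cotlar0}
\big(f(g o) - f(g o_0)\big)\big(f'(o) - f'(g^{-1} o_0)\big) = 0, \quad \forall o \in V, \; \forall g \notin F \Lambda F.
\end{equation}
If the first factor is non-zero, then $[o_0, o]$ contains an edge of $g^{-1}\cS$, and this edge separates $o$ from all of $\cS$. If the second factor is non-zero, an edge of $\cS$ likewise separates $o$ from all of $g^{-1}\cS$. If both were non-zero, each of these two edges would be strictly closer to $o$ than the other. This proves (\ref{cotlar0}).

Next we have the Cotlar type identity (compare \cite[Section 3.1]{MR})
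\begin{equation}\label{cotlar1}
\begin{split}
\langle z \, m_{f'}(x), m_{\bar f}(y) \rangle = {} & \langle m_f(z) \, m_{f'}(x), y \rangle + \langle m'_{f'}(z) \, x, m_{\bar f}(y) \rangle \\
& - \langle m_f(m'_{f'}(z)) \, x, y \rangle.
\end{split}
\end{equation}
For $z \in Nu_g$, $x \in Nu_{g'}$ and $y \in Nu_{g''}$ with $g \notin F \Lambda F$, it is (\ref{cotlar0}) at $o = g'o_0$. By H\"older's inequality, all four terms are continuous on $L^4(\cM)^3$. So (\ref{cotlar1}) holds for all $x, y, z \in \cM$ with $P_{F \Lambda F}(z) = 0$. Our given $z = (z_n)$ is also represented by the bounded sequence $(z_n - P_{F \Lambda F}(z_n))$. Hence (\ref{cotlar1}) holds for this $z$ and all $x, y \in \cM^\omega$.

Let $\cA_0 \subset \cA$ be the $\ast$-algebra generated by $N \odot \C[\Gamma]$ and the $m_f$, $f \in \cC$. For $S, T \in \cA_0$ and $x, y \in \cM^\omega$, we get
\begin{equation*}
\langle z \, T(x), S(y) \rangle = \langle S^*(z) \, T(x), y \rangle + \langle T^*(z^*)^* \, x, S(y) \rangle - \langle S^*\big(T^*(z^*)^*\big) \, x, y \rangle.
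\end{equation*}
Indeed, by covariance and linearity we may assume that $T = m_{f'} c'$ and $S^* = c \, m_f$, with $c, c' \in N \odot \C[\Gamma]$. Then $T^*(z^*)^* = m'_{f'}(z) c'$, and Lemma \ref{infinity} gives $m_f(m'_{f'}(z)c') = m_f(m'_{f'}(z))c'$. So the formula is (\ref{cotlar1}) applied to $c'x$ and $c^*y$.

For contractions $S, T \in \cA_0$ and $x, y \in \cM^\omega$, it follows that
\begin{equation*}
|\langle z \, T(x), S(y) \rangle| \leq \|S^*(z)\|_2 + 2 \|T^*(z^*)\|_2.
\end{equation*}
By Kaplansky's density theorem, this inequality extends to all $S, T \in (\cA)_1$. Take $S = T = 1 - e$.
\end{proof}

\subsection{Orthogonality of invariant states}

Let $\Gamma' = (\Upsilon'_1 \ast \cdots \ast \Upsilon'_{m'}) \rtimes \Lambda'$ be a second group satisfying Assumption A, with $\Gamma'_i = \Upsilon'_i \rtimes \Lambda'$. Let $\theta : L(\Gamma') \to p \cM p$ be a unital normal $\ast$-homomorphism, and write $\theta_g = \theta(u_g)$.

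\begin{df}
We say that $\theta$ is {\it coarse over} $N$ if the $L(\Gamma')$-$N$ bimodule $pL^2(\cM)$ is contained in a multiple of $\ell^2(\Gamma') \otimes L^2(N)$.
\end{df}

This is automatic if $N$ is a matrix algebra. We assume it for the rest of the section. Then the representation $(\Ad \theta_g)$ of $\Gamma'$ on $p L^2\langle \cM, e_N \rangle p = pL^2(\cM) \otimes_N L^2(\cM)p$ is contained in a multiple of the regular representation. In particular, its coefficients
\begin{equation*}
\Tr(\theta_g x e_N x^* \theta_g^* \, y e_N y^*) = \|E_N(y^* \theta_g x)\|_2^2, \quad x, y \in p\cM,
\end{equation*}
vanish at infinity. Hence $(\theta_{g_n})$ is a null sequence whenever $g_n \to \infty$.

\begin{prop}\label{orthogonal}
Let $\cE$ be a normal left $\cM$-module with a covariant representation of $C(X)$ which commutes with $N$. Let $\cA_\cE$ be the von Neumann algebra generated by $\cM$ and $C(X)$. Let $i \neq k$, and let $\varphi_i, \varphi_k$ be normal states on $\cA_\cE$ with $\varphi_i(p) = \varphi_k(p) = 1$, invariant under $\Ad \theta(\Upsilon'_i)$ and $\Ad \theta(\Upsilon'_k)$ respectively. Then $\varphi_i$ and $\varphi_k$ have orthogonal supports.
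\end{prop}

\begin{proof}
We first construct an $\cM$-bimodular u.c.p.\ map
\begin{equation*}
\Theta : \langle \cM, e_N \rangle = N \ovt \mathbf{B}(\ell^2(\Gamma)) \to \cA_\cE.
\end{equation*}
Since $A = C(X) \rtimes \Gamma$ is nuclear, the commuting representations of $N$ and $A$ define a $\ast$-homomorphism $\mu : N \otimes_{\min} A \to \cA_\cE$. Choose u.c.p.\ maps $\alpha_n : A \to \Mat_{d(n)}(\C)$ and $\beta_n : \Mat_{d(n)}(\C) \to A$ with $\beta_n \alpha_n \to \Id$ pointwise. Restrict $\alpha_n$ to $C^*_r(\Gamma)$, and extend it to $\mathbf{B}(\ell^2(\Gamma))$ by Arveson's theorem. As its range is finite dimensional, $\Id \otimes \alpha_n$ is defined on $N \ovt \mathbf{B}(\ell^2(\Gamma))$ by slice maps, and is u.c.p. Let $\Theta_0$ be a point-ultraweak cluster point of the maps $\mu \circ (\Id \otimes \beta_n) \circ (\Id \otimes \alpha_n)$. It is u.c.p.\ and agrees with the given representation on $N \odot \C[\Gamma]$.

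The group $\Gamma$ is weakly amenable with constant $1$ \cite[Proposition 4.1]{Ho}. So there are finitely supported functions on $\Gamma$, converging pointwise to $1$, whose Schur multipliers $\gamma_n$ on $\mathbf{B}(\ell^2(\Gamma))$ are completely contractive. Let $\Theta$ be a cluster point of $\Theta_0 \circ (\Id \otimes \gamma_n)$. For $x \in \cM$, the elements $(\Id \otimes \gamma_n)(x)$ lie in $N \odot \C[\Gamma]$ and converge ultraweakly to $x$. Thus $\Theta$ is a complete contraction which agrees with the given representation on $\cM$. It is therefore u.c.p.\ and $\cM$-bimodular.

Put $c = \|\varphi_i - \varphi_k\|$. The states $\varphi_i \Theta$ and $\varphi_k \Theta$ on $p\langle \cM, e_N \rangle p$ are invariant under $\Upsilon'_i$ and $\Upsilon'_k$ respectively. Approximate them weak$^*$ by normal states $\psi_i^\lambda, \psi_k^\lambda$, and approximate their difference by normal functionals $\rho^\lambda$ of norm at most $c$. By Day's convexity argument, we may assume that $\psi_i^\lambda, \psi_k^\lambda$ are asymptotically invariant in norm, and that $\|\psi_i^\lambda - \psi_k^\lambda - \rho^\lambda\| \to 0$. Let $\xi_i^\lambda, \xi_k^\lambda$ be the square roots of their densities. By the Powers--St\o rmer inequality, these unit vectors are asymptotically invariant under $\Upsilon'_i$ and $\Upsilon'_k$ respectively, and $\limsup_\lambda \|\xi_i^\lambda - \xi_k^\lambda\|^2 \leq c$.

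View these vectors in a multiple of $\ell^2(\Gamma')$. Let $Z_i \subset \Gamma'$ be the set of products $ha$, where $a \in \Lambda'$ and $h \in \Upsilon'$ is a reduced word beginning in $\Upsilon'_i$. The translates of $\Gamma' \backslash Z_i$ under the infinite group $\Upsilon'_i$ are pairwise disjoint. So $\xi_i^\lambda$ is asymptotically supported on $Z_i$, and likewise $\xi_k^\lambda$ on $Z_k$. Since $Z_i \cap Z_k = \varnothing$, we get $c = 2$. Normal states at distance $2$ have orthogonal supports.
\end{proof}

\subsection{The key result}

\begin{theo}\label{key}
Let $\Gamma, \Gamma'$ satisfy Assumption A, let $\cM = N \ovt L(\Gamma)$, and let $\theta : L(\Gamma') \to p\cM p$ be coarse over $N$.
\begin{enumerate}
\item The set $\{\theta_a : a \in \Lambda'\}$ is $\Lambda$-small. There is a row $w$ with $ww^* = p$ and $w^* \theta(L(\Lambda')) w \subset (N \ovt L(\Lambda))^\infty$.
\item For every such row $w$, every $i$ and every $h \in \Upsilon'_i \backslash \{e\}$, we have $P_\Lambda(w^* \theta_h w) = 0$.
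\end{enumerate}
\end{theo}

Theorem C is part (1) for $N = \Mat_n(\C)$.

\begin{proof}
Put $Q_i = \theta(L(\Upsilon'_i))$ and $R_i = \theta(L(\Gamma'_i))$. The algebra $Q_i$ is abelian, is regular in $R_i$, and contains a null sequence of unitaries. Apply Lemma \ref{location} to $Q_i$ and $\Gamma_0$, then to the remaining corner of $Q_i$ and $\Gamma_1$, and so on. For $0 \leq j \leq m$, we obtain rows $w_{ij}$ such that the projections $q_{ij} = w_{ij}w_{ij}^*$ commute with $R_i$, are mutually orthogonal for fixed $i$, and satisfy
\begin{equation}\label{pieces}
w_{ij}^* R_i w_{ij} \subset \cM_j^\infty, \qquad Q_i(p - q_{i0} - \cdots - q_{ij}) \npreceq \cM_j.
\end{equation}
Put $p_i = p - q_{i0}$. Let $a_n \to \infty$ in $\Lambda'$, and put $a = (\theta_{a_n}) \in \cM^\omega$. For $h \in \Upsilon'_i$, define
\begin{equation*}
z_h = p_i \, a \theta_h a^* = \big(p_i \, \theta_{a_n h a_n^{-1}}\big) \in \cM^\omega.
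\end{equation*}
This element commutes with $Q_i$. If $h \neq e$, then $a_n h a_n^{-1} \to \infty$ because the action is free, so $z_h \in \cH_0$. The projection of $z_h$ onto $\cL$ is $Q_ip_i$-central, so it vanishes by (\ref{pieces}) and Lemmas \ref{induced} and \ref{infinity}. Thus
\begin{equation}\label{zh}
z_h \in \cK, \quad \forall h \in \Upsilon'_i \backslash \{e\}.
\end{equation}

{\bf Proof of (1).} For $h \neq e$, the vector functional of $z_h$ on $\cA$ is invariant under $\Ad \theta(\Upsilon'_i)$. Indeed, $z_h$ is $Q_i$-central, and $\cA$ commutes with the right action on $\cK$. Let $e_i \in \cA$ be the supremum of the supports of these functionals, for $h \in \Upsilon'_i \backslash \{e\}$. Proposition \ref{orthogonal} gives $e_1 e_2 = 0$.

Fix $i$, and put $\zeta = (1 - e_i) e_\cK(a) \in \cK$. Since $(R_i)_1 q_{i0}$ is $\Lambda$-small, we have $e_\cK(a) = e_\cK(p_i a)$. Consider the vectors $\zeta_h = z_h \zeta \theta_h^*$, for $h \in \Upsilon'_i$. By Lemma \ref{infinity}, $\zeta \cM \subset (1 - e_i)\cH$. Also $z_h^* = z_{h^{-1}}$. For $h \neq h'$, Proposition \ref{pingpong} therefore yields
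\begin{equation*}
\langle \zeta_h, \zeta_{h'} \rangle = \langle z_{h'^{-1}h} \, (\zeta \theta_{h^{-1}h'}), \zeta \rangle = 0.
\end{equation*}
On the other hand, for every $h$,
\begin{equation*}
\langle \zeta_h, a \rangle = \langle \zeta, z_h^* a \theta_h \rangle = \langle \zeta, p_i a \rangle = \langle \zeta, e_\cK(a) \rangle = \|\zeta\|^2.
\end{equation*}
An infinite bounded orthogonal family tends weakly to $0$, so $\zeta = 0$. Hence $e_\cK(a)$ is fixed by both $e_1$ and $e_2$, which means that $e_\cK(a) = 0$.

Suppose that $\{\theta_b : b \in \Lambda'\}$ is not $\Lambda$-small, and let $F_n$ be finite sets increasing to $\Gamma$. There are $\varepsilon > 0$ and $a_n \in \Lambda'$ with $\|(1 - P_{F_n \Lambda F_n})(\theta_{a_n})\|_2 \geq \varepsilon$. Then $a_n \to \infty$ and $\|e_\cK(a)\| \geq \varepsilon$, a contradiction. The row $w$ is now provided by Lemma \ref{location}.

{\bf Proof of (2).} Fix a row $w$ as in (1) and a sequence $a_n \to \infty$ in $\Lambda'$.

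\begin{claim}\label{vertices}
For every $i$, we have $q_{i0} + \cdots + q_{im} = p$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{vertices}$]
Let $p' = p - \sum_j q_{ij}$, fix $h \in \Upsilon'_i \backslash \{e\}$, and put $z = p' z_h \in \cK$. Then $\|z\|_2 = \|p'\|_2$ and $z$ is $Q_ip'$-central. Let $E$ be the spectral measure of $C(X)$ on $\cK$. Let $\varepsilon > 0$. By (1), there is a finite set $F$ such that all the elements $p' \theta_{a_n} \theta_h \theta_{a_n}^*$ lie within $\varepsilon$ of the range of $P_{F \Lambda F \Lambda F}$. The set $F \Lambda F \Lambda F o_0$ is contained in a ball $V_0$ of $\cT$. The measure $\langle E(\cdot) z, z \rangle$ is the weak$^*$ limit along $\omega$ of the spectral measures of these elements, and $V_0$ is closed in $X$. Hence $\langle E(V_0)z, z \rangle \geq \|z\|_2^2 - \varepsilon^2$.

It follows that $z = E(V)z = \sum_j E(\Gamma o_j) z$. By Lemma \ref{infinity}, $E(\Gamma o_j)\cK$ is a sub-bimodule, and the projections $E(\{g o_j\})$ show that it is induced from $\Gamma_j$. Since $Q_i p' \npreceq \cM_j$ for all $j$, Lemma \ref{induced} gives $z = 0$. So $p' = 0$.
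\end{proof}

\begin{claim}\label{noedge}
For every $i$, we have $q_{i0} = 0$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{noedge}$]
We have $(w^* \theta_{a_n} w)(w^* w_{ij})(w_{ij}^* \theta_{a_n}^* w_{ij}) = w^* w_{ij}$. Lemma \ref{mixing} gives $w^* w_{ij} \in \cM_j^\infty$, and therefore $w^* R_i q_{ij} w \subset \cM_j^\infty$.

Fix $j \geq 1$, and let $\cE$ be the Hilbert space of square summable rows with entries in $L^2(\cM)$. Let $f \in C(X)$ act on $\cE$ by $\sum_g f(g o_j) P_{\{g\}}$. Then $\cA_\cE$ commutes with the right action of $\cM_j^\infty$. Put $\xi_i = (q_{i0} + q_{ij}) w \in \cE$. For $y \in \cU(R_i)$ we have $y \xi_i = \xi_i (\xi_i^* y \xi_i)$, and $\xi_i^* y \xi_i$ is a unitary of the corner of $\cM_j^\infty$ cut out by $\xi_i^* \xi_i$. So the vector functional of $\xi_i$ on $\cA_\cE$ is invariant under $\Ad y$. For $k \neq i$, Proposition \ref{orthogonal} gives
\begin{equation*}
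0 = \langle \xi_i, \xi_k \rangle = \tau\big((q_{i0} + q_{ij})(q_{k0} + q_{kj})\big).
\end{equation*}
As $j$ is arbitrary, $q_{i0}$ is orthogonal to $q_{k0}, \dots, q_{km}$. Their sum is $p$, by Claim \ref{vertices}.
\end{proof}

Now $p_i = p$, so (\ref{zh}) says that $(\theta_{a_n h a_n^{-1}}) \in \cK$. Since $\cK$ is a bimodule and $\sum_l \|w_l\|_2^2 < \infty$, we get $\lim_\omega \|P_\Lambda(w^* \theta_{a_n h a_n^{-1}} w)\|_2 = 0$. But $w^* \theta_{a_n} w \in \cM_0^\infty$, so each of these norms equals $\|P_\Lambda(w^* \theta_h w)\|_2$.
\end{proof}

\section{$\Gamma$ is W$^*$-superrigid for $\Gamma$ satisfying Assumption B}\label{superrigid}

\subsection{Properties of the group $\Gamma$ and of the comultiplication}\label{setting}

In this section, $\Gamma$ satisfies Assumption B. Put $M = L(\Gamma)$ and $B = L(\Lambda)$. Both are ${\rm II_1}$ factors.

\begin{prop}\label{properties}
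The following are true.
\begin{enumerate}
\item $\Lambda$ is relatively ICC in $\Gamma$. So is every subgroup which contains an infinite subgroup of $\Lambda$ and an element outside $\Lambda$.
\item For every $j$ and $h \in K_j \backslash \{e\}$, there is a finite set $F \subset \Gamma$ such that $K_j \subset \Lambda F \Lambda$ and $A_j \subset h^{-1} \Lambda F \Lambda h^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By malnormality, an element which centralizes an infinite subgroup of $g \Lambda g^{-1}$ lies in $g \Lambda g^{-1}$. The first statement follows because $\Lambda$ is ICC, and the second because $\Lambda \cap g \Lambda g^{-1} = \{e\}$ for $g \notin \Lambda$.

(2) Let $F$ be a set of representatives for the $A_j$-orbits in $K_j$. Then $K_j \subset \Lambda F \Lambda$. For $a \in A_j$ we have $h \cdot a h a^{-1} \in K_j$, so $hah \in \Lambda F \Lambda$.
\end{proof}

Let $\beta : L(H) \to M^t$ be as in Theorem A. Then $H$ is ICC. Choose an integer $k$ and a projection $r \in B^k$ with $(\Tr \otimes \tau)(r) = t$. Use $\beta$ to identify
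\begin{equation*}
L(H) = rM^kr, \quad \text{and put} \quad D = rB^kr.
\end{equation*}
We are free to conjugate the family $(v_s)$ by a unitary of $rM^kr$, and the results of this subsection hold for every such choice.

Choose $b_1, \dots, b_n \in (\Mat_{1,k}(\C) \otimes B)r$ with $\sum_i b_i b_i^* = 1$. Then $\pi(x) = [b_i^* x b_j]_{i,j}$ is an isomorphism of $M$ onto a corner $pL(H)^np$, where $p$ has trace $1/t$ and $\pi(B) = pD^np$. Write $\pi(x) = \sum_s c_s(x) \otimes v_s$, and define the amplified comultiplication
\begin{equation*}
\theta : M \to \cM = \Mat_n(\C) \otimes M^k \ovt M^k, \qquad \theta(x) = \sum_{s \in H} c_s(x) \otimes v_s \otimes v_s.
\end{equation*}
With $d = nk^2$, we have $\cM = \Mat_d(\C) \otimes L(\Gamma \times \Gamma)$. There are thus two ways of writing $\cM = N \ovt L(\Gamma)$, with $N = M^d$. In both cases $\theta$ is coarse over $N$. Indeed, the left $L(H)$-module $rL^2(M^k)$ is contained in a multiple of $\ell^2(H)$. Let $H$ act diagonally on $rL^2(M^k) \otimes rL^2(M^k)$, and let $M$ act on the right of either leg. By Fell's absorption principle, this bimodule is contained in a multiple of $\ell^2(H) \otimes L^2(M)$. That property is preserved when we tensor by matrix algebras and restrict along $\pi$.

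\begin{prop}\label{positive}
The following are true.
\begin{enumerate}
\item For $\kappa > 0$, the set $\{v_s : \|c_s(u_a)\|_2 \geq \kappa \text{ for some } a \in \Lambda\}$ is $\Lambda$-small in $M^k$.
\item For every finite set $F \subset \Gamma$ and every $\nu \geq 1$, the set $\{\pi(u_g) : g \in (F \cup \Lambda)^\nu\}$ has positive height.
\end{enumerate}
\end{prop}

\begin{proof}
The $v_s$ are orthogonal, so for $a \in \Lambda$ and $F \subset \Gamma$ finite,
\begin{equation*}
\|(1 - P_{\Gamma \times F \Lambda F})(\theta_a)\|_2^2 = \|r\|_2^2 \sum_{s \in H} \|c_s(u_a)\|_2^2 \, \|(1 - P_{F \Lambda F})(v_s)\|_2^2.
\end{equation*}
Hence (1) follows from Theorem \ref{key}(1).

We turn to (2). Put $\Xi = \Lambda \times \Lambda$ and $\Omega = (\Gamma \backslash \Lambda) \times (\Gamma \backslash \Lambda)$, where $\Gamma \backslash \Lambda$ is the complement of $\Lambda$. By Theorem \ref{key}(1) applied to both legs, $\{\theta_a : a \in \Lambda\}$ is $\Xi$-small. For $g \notin \Xi$, the group $\Xi \cap g \Xi g^{-1}$ lies in $\Gamma \times \{e\}$ or in $\{e\} \times \Gamma$. If $a_j \to \infty$ in $\Lambda$, then $(\theta_{a_j})$ is null with respect to each leg, so it is $\Xi$-mixing. Lemma \ref{location} provides a row $w$ with $ww^* = \theta(1)$ and $w^* \theta(B) w \subset \cM_\Xi^\infty$. Theorem \ref{key}(2) applies to this row, for both legs. It shows that
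\begin{equation}\label{omega}
\text{the entries of } w^* \theta_h w \text{ are supported on } \Omega, \quad \forall h \in \Upsilon_i \backslash \{e\}.
\end{equation}

For $x = \sum_{g \in \Gamma \times \Gamma} x_g \otimes u_g \in \cM$, put $|x|_1 = \sum_g \|x_g\|$. Call a bounded subset of $\cM$ {\it sparse} if for every $\varepsilon > 0$ there is $C$ such that each of its elements lies at $\|\cdot\|_2$-distance at most $\varepsilon$ from $\{x : |x|_1 \leq C\}$. Finite sets are sparse. Sparseness is preserved by finite unions, by sums and by uniform $\|\cdot\|_2$-approximation. It is also preserved by products, because $|\cdot|_1$ is submultiplicative and dominates the operator norm.

\begin{claim}\label{triangle}
Let $x_1, x_2, x_3 \in \cM$, with $x_1$ and $x_3$ supported on $\Omega$. Then the set $\{P_\Xi(x_1 y x_2 y' x_3) : y, y' \in (\cM_\Xi)_1\}$ is sparse.
\end{claim}

\begin{proof}[Proof of Claim $\ref{triangle}$]
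The map $P_\Omega$ is bounded on $\cM$. By Kaplansky's density theorem and linearity, we may thus assume that $x_i = u_{g_i}$ with $g_1, g_3 \in \Omega$. Consider the pairs $(\sigma, \sigma') \in \Xi \times \Xi$ with $g_1 \sigma g_2 \sigma' g_3 \in \Xi$. We have $\Xi \cap g \Xi g^{-1} = \{e\}$ for $g \in \Omega = \Omega^{-1}$. So in such a pair, each of $\sigma, \sigma'$ determines the other. Summing over these pairs, the Cauchy--Schwarz inequality gives
\begin{equation*}
|P_\Xi(u_{g_1} y u_{g_2} y' u_{g_3})|_1 \leq \sum_{(\sigma, \sigma')} \|y_\sigma\| \, \|y'_{\sigma'}\| \leq d \, \|y\|_2 \|y'\|_2 \leq d. \qedhere
\end{equation*}
\end{proof}

Fix $j$, and take $h$ and $F$ as in Proposition \ref{properties}(2). Each $a \in A_j$ can be written $a = h^{-1} b g b' h^{-1}$, with $b, b' \in \Lambda$ and $g \in F$. Then
\begin{equation*}
w^* \theta_a w = P_\Xi\big( (w^* \theta_{h^{-1}} w)(w^* \theta_b w)(w^* \theta_g w)(w^* \theta_{b'} w)(w^* \theta_{h^{-1}} w) \big).
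\end{equation*}
Since $\sum_l w_l w_l^*$ converges to $\theta(1)$ in $\|\cdot\|_2$, the sums in this matrix product converge in $\|\cdot\|_2$, uniformly in $b$ and $b'$. By (\ref{omega}) and Claim \ref{triangle}, each entry of $w^* \theta_a w$ ranges over a sparse set as $a$ ranges over $A_j$. Hence $\{\theta_a : a \in A_j\}$ is sparse. As $\Lambda = A_1 \cdots A_l$, the set $\{\theta_a : a \in \Lambda\}$ is sparse. So is $\{\theta_g : g \in (F \cup \Lambda)^\nu\}$, for any finite $F$ and any $\nu$.

Let $\theta_g$ belong to this last set, and take $x$ with $\|\theta_g - x\|_2 \leq \frac12 \|\theta(1)\|_2$ and $|x|_1 \leq C$, where $C$ does not depend on $g$. Then $|\langle \theta_g, x \rangle| \geq \frac12 \|\theta(1)\|_2^2$. So the Fourier coefficient of $\theta_g$ at some $(g_1, g_2) \in \Gamma \times \Gamma$ has $2$-norm at least $\|\theta(1)\|_2^2 / 2C$. On the other hand, this $2$-norm is at most
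\begin{equation*}
\sum_{s \in H} \|c_s(u_g)\|_2 \, \|P_{\{g_1\}}(v_s)\|_2 \, \|P_{\{g_2\}}(v_s)\|_2 \leq k^2 \max_{s \in H} \|c_s(u_g)\|_2.
\end{equation*}
Here we used that the $v_s$ are orthogonal vectors of norm at most $1$, and that $P_{\{g_i\}}$ has rank $k^2$ on $L^2(M^k)$. This proves (2).
\end{proof}

\subsection{The algebra $L(\Lambda)$ comes from a subgroup of $H$}

Consider the subgroup
\begin{equation*}
\Sigma = \{s \in H : v_s \in D\},
\end{equation*}
which depends on the chosen conjugate of $(v_s)$. It is always almost malnormal in $H$. Indeed, suppose that $\Sigma \cap s \Sigma s^{-1}$ contains distinct elements $s_1, s_2, \dots$. Then $(v_{s_j})$ is a null sequence in $B^k$, and $v_{s_j} v_s v_{s^{-1} s_j s}^* = v_s$. So $v_s \in D$, by Lemma \ref{mixing}.

\begin{prop}\label{subgroup}
After a unitary conjugation of $(v_s)$, we have $L(\Sigma) = D$.
\end{prop}

\begin{proof}
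Let $A$ be a non-trivial abelian normal subgroup of $\Lambda$. It is infinite, since $\Lambda$ is torsion-free. Take distinct elements $a_j \in A$. By Proposition \ref{positive}(2), there are $\kappa > 0$ and $s_j \in H$ with $\|c_{s_j}(u_{a_j})\|_2 \geq \kappa$. Since $u_{a_j} \to 0$ weakly, $s_j \to \infty$. Let $\sigma = (s_j)$ in the ultrapower group $H^\omega$, and put $\Sigma_0 = H \cap \sigma H \sigma^{-1}$.

The space $\Mat_n(\C) \otimes \ell^2(H \sigma H)$ is a sub-bimodule of $L^2((L(H)^n)^\omega)$ over $L(H)^n$. The partition of $H \sigma H$ into the cosets $s \sigma H$ shows that it is induced from $\Sigma_0$. The projection of $(\pi(u_{a_j}))$ onto this bimodule is non-zero, and it is $\pi(L(A))$-central because $A$ is abelian. Lemma \ref{induced} gives
\begin{equation}\label{AinSigma}
\pi(L(A)) \preceq L(\Sigma_0)^n.
\end{equation}
In particular, $\Sigma_0$ is infinite.

Now use the notation of Subsection \ref{boundary} for $M^k = \Mat_k(\C) \otimes L(\Gamma)$. The sequence $(v_{s_j})$ is null, and it is $\Lambda$-small by Proposition \ref{positive}(1). So $\eta = (v_{s_j})$ belongs to $\cL$. Apply Lemma \ref{location} to $L(\Sigma_0) \subset rM^kr$ and $\Lambda$, and let $w$ and $q = ww^*$ be the result. For $s \in \Sigma_0$, we have $\sigma^{-1} s \sigma \in H$ and
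\begin{equation*}
v_s \, (r - q)\eta \, v_{\sigma^{-1} s \sigma}^* = (r - q)\eta.
\end{equation*}
Lemmas \ref{induced} and \ref{infinity} give $(r - q)\eta = 0$, that is, $q = r$. Since $B$ is a factor, $w^*w$ is equivalent to $r$ in $(B^k)^\infty$. Composing $w$ with such an equivalence, we get a unitary of $rM^kr$ which conjugates $L(\Sigma_0)$ into $D$. After this conjugation we have $\Sigma_0 \subset \Sigma$, and (\ref{AinSigma}) still holds.

Next apply Lemma \ref{location} inside $L(H)^n$, to $\pi(L(A))$ and the almost malnormal subgroup $\Sigma$. Call the resulting row $w'$. It is non-zero by (\ref{AinSigma}). As $A$ is normal in $\Lambda$, the projection $w'w'^*$ commutes with $\pi(B) = pD^np$, and $w'^* D^n w' \subset (L(\Sigma)^n)^\infty$. By Proposition \ref{properties}(1), $B' \cap M = \C 1$, so $w'w'^* = p$. Choose finitely many $y_i \in D^np$ with $\sum_i y_i y_i^* = 1$. The row $W = [y_i w'_l]_{i,l}$ satisfies
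\begin{equation*}
WW^* = 1, \qquad W^* D^n W \subset (L(\Sigma)^n)^\infty.
\end{equation*}
For $s \in \Sigma$ we have $(1 \otimes v_s) W (W^* (1 \otimes v_s)^* W) = W$. Since $\Sigma$ is infinite, Lemma \ref{mixing} shows that the entries of $W$ lie in $L(\Sigma)^n$. Therefore $D^n = W(W^* D^n W)W^* \subset L(\Sigma)^n$.
\end{proof}

\subsection{Proof of Theorem A}

Strong solidity, the Haagerup property and the c.m.a.p.\ are given by \cite[Theorem A]{Ho}. We prove the rigidity statement in two steps.

{\bf First step: the subgroup $\Lambda$.} By Proposition \ref{subgroup}, we may assume that $L(\Sigma) = D$. As $D$ is a factor, $\Sigma$ is ICC. We apply Theorem \ref{height} to $\cG = \{\pi(u_a) : a \in \Lambda\}$. Conditions (1) and (3) hold by Propositions \ref{properties}(1) and \ref{positive}(2). For condition (2), suppose that $\cG'' = pL(\Sigma)^np \preceq L(C_H(s))^n$. Then a conjugate of $s$ centralizes a finite index subgroup of $\Sigma$. This conjugate lies in $\Sigma$ by almost malnormality, and it is trivial since $\Sigma$ is ICC. So $s = e$.

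We conclude that $t = 1$. From now on we take $k = n = 1$ and $\pi = \Id$, so that $L(H) = M$. After a unitary conjugation, $u_a \in \T H$ for all $a \in \Lambda$. For this choice of $(v_s)$, the subgroup $\Sigma = \{s : v_s \in B\}$ satisfies $\T \Sigma = \T \Lambda$. Thus $\Sigma \cong \Lambda$ is torsion-free. Being almost malnormal, it is malnormal in $H$.

{\bf Second step: the subgroups $K_j$.} Fix $j$ and write $K = K_j$. Let $A \subset A_j$ be a non-trivial normal subgroup of $\Lambda$. Both $A$ and $K$ are infinite. For $a \in \Lambda$, the subgroups $K$ and $aKa^{-1}$ commute and are normalized by $A$. So we may form the group
\begin{equation*}
G_a = (K \cdot aKa^{-1}) \rtimes A.
\end{equation*}
It is relatively ICC and has positive height, by Propositions \ref{properties} and \ref{positive}(2).

We check that $L(G_a) \npreceq L(C_H(s))$ for $s \neq e$. Suppose first that $s$ lies in a conjugate of $\Sigma$. By malnormality, so does $C_H(s)$. But $L(K) \npreceq B = L(\Sigma)$, because $K$ meets every conjugate of $\Lambda$ trivially. Suppose now that $s$ lies in no conjugate of $\Sigma$. By malnormality again, $C_H(s)$ meets every conjugate of $\Sigma$ trivially. Since $L(A)$ is the algebra of an infinite subgroup of $\Sigma$, we get $L(A) \npreceq L(C_H(s))$.

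Theorem \ref{height} now provides a unitary $w_a$ adapted to $G_a$. The group $G_a$ contains both $G_e$ and $aG_ea^{-1}$. So the three unitaries $w_e$, $w_a$ and $w_a u_a$ are all adapted to $G_e$. By Lemma \ref{glue},
\begin{equation*}
w_e u_a w_e^* = (w_a w_e^*)^* (w_a u_a w_e^*) \in \T H.
\end{equation*}
Hence $w_e$ is adapted to $\Lambda$. So is $1$, and Lemma \ref{glue} gives $w_e \in \T H$. Therefore $u_h \in \T H$ for all $h \in K$.

Since $\Lambda, K_1, \dots, K_l$ generate $\Gamma$, we have $\T \Gamma \subset \T H$. Both $(u_g)$ and $(v_s)$ are orthonormal bases of $L^2(M)$, so $\T \Gamma = \T H$. Thus $v_s = \chi(s) u_{\delta(s)}$ for a bijection $\delta : H \to \Gamma$ and scalars $\chi(s) \in \T$, and both $\delta$ and $\chi$ are multiplicative. Undoing the unitary conjugations gives the formula in Theorem A. \qed

\section{The class of groups satisfying Assumption B}\label{examples}

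\subsection{Proof of Theorem B}

Write $\Z \wr \Z = W \rtimes \langle \gamma \rangle$, with $W = \bigoplus_\Z \Z$. Put
\begin{equation*}
\Lambda = (\Z \wr \Z) \times (\Z \wr \Z), \qquad A_1 = W \times \langle \gamma \rangle, \qquad A_2 = \langle \gamma \rangle \times W.
\end{equation*}
The group $\Lambda$ is metabelian, torsion-free, ICC and generated by four elements, and $\Lambda = A_1A_2$. The subgroups $W \times \{e\} \subset A_1$ and $\{e\} \times W \subset A_2$ are abelian and normal in $\Lambda$. Each $A_i$ is free abelian of countably infinite rank, so we may choose an isomorphism $\rho_i : A_i \to \Q_{>0}$. Let $A_i$ act on $K_i = \Q$ by multiplication through $\rho_i$. There are three orbits. Let $\Upsilon_i$ be the induced module
\begin{equation*}
\Upsilon_i = \Z[\Lambda] \otimes_{\Z[A_i]} K_i = \bigoplus_{\Lambda/A_i} \Q.
\end{equation*}

The action of $\Lambda$ on $\Upsilon_i \backslash \{0\}$ is free. Indeed, suppose that $a$ fixes a non-zero element. Then $a$ permutes its finite support, so a power $a^\nu$ with $\nu \geq 1$ fixes a coset $bA_i$ in the support. The element $b^{-1}a^\nu b \in A_i$ then fixes a non-zero rational number. Hence $a^\nu = e$, and so $a = e$.

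Thus $\Gamma = (\Upsilon_1 \ast \Upsilon_2) \rtimes \Lambda$ satisfies Assumption B. It is torsion-free, and it is generated by the four generators of $\Lambda$ and the two elements $h_i = 1 \in K_i$. For $a \in A_1$ and positive integers $\mu, \nu$, the relation $a h_1^\nu a^{-1} = h_1^\mu$ holds if and only if $\rho_1(a) = \mu/\nu$. So the continuum many choices of $\rho_1$ give distinct kernels of the map $\F_6 \to \Gamma$. There are only countably many homomorphisms from $\F_6$ to a given countable group. We therefore obtain continuum many isomorphism classes.

By Theorem A, the factors of non-isomorphic groups in this family are not stably isomorphic, and they have trivial fundamental group. Moreover, every automorphism of $L(\Gamma)$ is, up to an inner one, of the form $u_g \mapsto \chi(g) u_{\delta(g)}$. By Lemma \ref{glue}, such an automorphism is inner only if $\chi = 1$ and $\delta$ is inner. This gives the formula for $\Out(L(\Gamma))$. \qed

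\subsection{Assumption A is not enough}\label{sharp}

Let $\Lambda$ be any infinite torsion-free amenable group, ICC or not. For a non-trivial finite abelian group $C$, take $\Upsilon_i = \bigoplus_\Lambda C$ with the shift action. Assumption A holds, and $L(\Gamma)$ depends on $C$ only through $|C|$. The choices $C = \Z/4\Z$ and $C = (\Z/2\Z)^2$ thus give isomorphic factors, although only the first group has an element of order $4$. So some condition on the $\Lambda$-modules $\Upsilon_i$ is needed in Theorem A.

Finally, let $\Gamma$ satisfy Assumption A with $\Lambda$ not ICC. Take a unitary $z$ in the center of $L(\Lambda)$ with $z \notin \T \Gamma$. There is an automorphism $\alpha$ of $L(\Gamma)$ which equals $\Ad z$ on $L(\Gamma_1)$ and the identity on the other $L(\Gamma_j)$. Each $\Gamma_j$, $j \geq 1$, is relatively ICC, by the proof of Proposition \ref{properties}(1). Suppose that $\alpha(u_g) = \chi(g) w u_{\delta(g)} w^*$ for all $g$. Lemma \ref{glue} applied to $\Gamma_2$ gives $w \in \T \Gamma$. Applied to $\Gamma_1$, it then gives $z \in \T \Gamma$, a contradiction. So the conclusion of Theorem A can hold only if $\Lambda$ is ICC.

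\begin{thebibliography}{99}

\bibitem{BeC} S. Belinschi, M. Capitaine, {\it Strong convergence of tensor products of independent G.U.E. matrices.} arXiv:2205.07695.

\bibitem{BV} M. Berbec, S. Vaes, {\it W$^*$-superrigidity for group von Neumann algebras of left-right wreath products.} Proc. London Math. Soc. {\bf 108} (2014).

\bibitem{BoC} C. Bordenave, B. Collins, {\it Norm of matrix-valued polynomials in random unitaries and permutations.} arXiv:2304.05714.

\bibitem{BC} R. Boutonnet, A. Carderi, {\it Maximal amenable von Neumann subalgebras arising from maximal amenable subgroups.} Geom. Funct. Anal. {\bf 25} (2015).

\bibitem{BO} N. P. Brown, N. Ozawa, {\it C$^*$-algebras and finite-dimensional approximations.} Graduate Studies in Mathematics {\bf 88}, Amer. Math. Soc., 2008.

\bibitem{CI} I. Chifan, A. Ioana, {\it Amalgamated free product rigidity for group von Neumann algebras.} Adv. Math. {\bf 329} (2018).

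\bibitem{CIOS} I. Chifan, A. Ioana, D. Osin, B. Sun, {\it Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity.} Ann. of Math. {\bf 198} (2023).

\bibitem{CS} I. Chifan, T. Sinclair, {\it On the structural theory of ${\rm II_1}$ factors of negatively curved groups.} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 46} (2013).

\bibitem{Ha} B. Hayes, {\it A random matrix approach to the Peterson--Thom conjecture.} Indiana Univ. Math. J. {\bf 71} (2022).

\bibitem{HJK} B. Hayes, D. Jekel, S. Kunnawalkam Elayavalli, {\it Consequences of the random matrix solution to the Peterson--Thom conjecture.} arXiv:2308.14109.

\bibitem{Ho} C. Houdayer, {\it Strongly solid group factors which are not interpolated free group factors.} Math. Ann. {\bf 346} (2010); arXiv:0901.3866.

\bibitem{HS} C. Houdayer, D. Shlyakhtenko, {\it Strongly solid ${\rm II_1}$ factors with an exotic MASA.} Int. Math. Res. Not. (2011).

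\bibitem{Io1} A. Ioana, {\it Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors.} Geom. Funct. Anal. {\bf 22} (2012).

\bibitem{Io2} A. Ioana, {\it Cartan subalgebras of amalgamated free product ${\rm II_1}$ factors.} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 48} (2015).

\bibitem{IPV} A. Ioana, S. Popa, S. Vaes, {\it A class of superrigid group von Neumann algebras.} Ann. of Math. {\bf 178} (2013).

\bibitem{KV} A. S. Krogager, S. Vaes, {\it A class of ${\rm II_1}$ factors with exactly two group measure space decompositions.} J. Math. Pures Appl. {\bf 108} (2017); arXiv:1512.06677.

\bibitem{MR} T. Mei, \'E. Ricard, {\it Free Hilbert transforms.} Duke Math. J. {\bf 166} (2017); arXiv:1605.02125.

\bibitem{OAI} OpenAI, {\it An isomorphism of the free group factors.} Preprint, 2026, github.com/openai/math.

\bibitem{Oz} N. Ozawa, {\it A comment on free group factors.} Banach Center Publ. {\bf 89} (2010).

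\bibitem{OP} N. Ozawa, S. Popa, {\it On a class of ${\rm II_1}$ factors with at most one Cartan subalgebra.} Ann. of Math. {\bf 172} (2010).

\bibitem{Po83} S. Popa, {\it Maximal injective subalgebras in factors associated with free groups.} Adv. Math. {\bf 50} (1983).

\bibitem{Po06} S. Popa, {\it Strong rigidity of ${\rm II_1}$ factors arising from malleable actions of $w$-rigid groups I.} Invent. Math. {\bf 165} (2006).

\bibitem{PV10} S. Popa, S. Vaes, {\it Group measure space decomposition of ${\rm II_1}$ factors and W$^*$-superrigidity.} Invent. Math. {\bf 182} (2010).

\bibitem{PV22} S. Popa, S. Vaes, {\it W$^*$-rigidity paradigms for embeddings of ${\rm II_1}$ factors.} Comm. Math. Phys. {\bf 395} (2022); arXiv:2102.01664.

\bibitem{Va} S. Vaes, {\it Normalizers inside amalgamated free product von Neumann algebras.} Publ. Res. Inst. Math. Sci. {\bf 50} (2014).

\end{thebibliography}

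\end{document}
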